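\documentclass[11pt,leqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cut}{\operatorname{cap}}
\newcommand{\mc}{\operatorname{mincut}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Superpolynomial lower bounds for cut sparsifiers of constant quality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that vertex cut sparsifiers of constant quality and polynomial size do not
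exist in general. For every large $k$ we give an explicit network with $k$ terminals
such that any network which reproduces its terminal cuts within a factor $q$ has at
least $\exp\big(c(\log k)^2/(q^4(\log\log k)^2)\big)$ vertices. No assumption is made
on how the sparsifier is built. In particular, polynomially many Steiner vertices
cannot bring the quality below $(\log k)^{1/4-o(1)}$. The main ingredient is a sharp
approximation theorem: on $n$ points of $L_1$, the Rademacher projection is close to a
map whose average Lipschitz constant has order $(\log n)^{1/4}$. One step of its proof is loosely inspired by the
method of compression onto seeds that Altschuler, Dodos, Tikhomirov and Tyros
introduced for metric Poincar\'e inequalities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

By a \emph{network} we mean a finite undirected graph $G=(V_G,E_G)$ whose edges carry
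positive capacities $c_G(u,v)$. For $U\subseteq V_G$, let $\cut_G(U)$ be the total
capacity of the edges with exactly one endpoint in $U$. Given a set $T\subseteq V_G$ of
$k$ \emph{terminals}, put
\[
\mc_G(S):=\min\big\{\cut_G(U)\colon U\subseteq V_G,\ U\cap T=S\big\}
\qquad (S\subseteq T).
\]
These numbers decide which single-commodity flows can be routed between the terminals.
When $G$ is much larger than $k$, one would like to replace it by a small network with
nearly the same cut values. The following notion goes back to
Hagerup--Katajainen--Nishimura--Ragde \cite{HKNR98} in the exact case, and to Moitra
\cite{Mo09} in the approximate case.

\begin{definition}[Cut sparsifier]\label{def:sparsifier}
Let $G$ and $H$ be networks with the same terminal set $T$. We say that $H$
\emph{dominates} $G$ if\, $\mc_H(S)\geqslant \mc_G(S)$ for all $S\subseteq T$. We say
that $H$ is a \emph{cut sparsifier of $G$ of quality $q\geqslant1$} if
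\[
\mc_G(S)\leqslant \mc_H(S)\leqslant q\,\mc_G(S)\qquad\text{for all } S\subseteq T.
\]
The elements of\, $V_H\setminus T$ are called \emph{Steiner vertices}.
\end{definition}

Most of what is known for general networks concerns the two ends of the trade-off
between size and quality. With no Steiner vertices, quality $O(\log k/\log\log k)$ is
always attainable \cite{Mo09,CLLM10,EGK14,MM16}, and quality
$\Omega(\sqrt{\log k}/\log\log k)$ is sometimes necessary \cite{MM16}. For quality one,
$2^{2^k}$ vertices suffice \cite{HKNR98} and $2^{\Omega(k)}$ may be needed
\cite{KR13,KR14}. The study of the range in between was taken up by Chuzhoy \cite{Ch12}
and by Andoni--Gupta--Krauthgamer \cite{AGK14}; see \cite{CT25} for a recent account.
Its most basic question is the following.
\medskip

\begin{center}
\textit{Does every network with $k$ terminals have a cut sparsifier\\
of quality $O(1)$ with $k^{O(1)}$ vertices?}
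\end{center}
\medskip

This article answers the question in the negative.

\subsection{Incompressibility of terminal cuts}

The answer is positive in several important cases. If all capacities are at least one
and the edges at the terminals have total capacity $C$, then $O(C^3)$ vertices suffice
\cite{Ch12,KW20}. Sparsifiers of quality $1+\varepsilon$ and size polynomial in
$k/\varepsilon$ exist for quasi-bipartite networks \cite{AGK14,JLLS23} and for planar
networks \cite{CT25}.

The closest negative results concern sparsifiers obtained by contracting sets of
vertices. Chen and Tan \cite{CT25} proved that such cut sparsifiers of quality
$1+\varepsilon$ may need $k^{\widetilde\Omega(1/\varepsilon)}$ vertices. For the more
demanding task of preserving multicommodity flows, they showed in \cite{CT24} that
contractions of bounded size cannot achieve a certain quality slightly above one. Chen,
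Tan and Yang \cite{CTY26} then proved that convex combinations of contractions with
$k\cdot2^{(\log k)^{\Omega(1)}}$ vertices may have flow quality $\Omega((\log k)^{0.3})$.
We know of no published superpolynomial lower bound for cut sparsifiers of any fixed
quality $q>1$. Our main result gives one for every $q$ and for arbitrary sparsifiers.

\begin{theorem}[Incompressibility of terminal cuts]\label{thm:main}
There is a universal constant $c>0$ with the following property. For every sufficiently
large $k$ there is a network $G$ with $k$ terminals such that, for every $q\geqslant1$,
every cut sparsifier $H$ of\, $G$ of quality $q$ satisfies
\begin{equation}\label{eq:main}
|V_H|\geqslant \exp\Big(\frac{c}{q^4}\Big(\frac{\log k}{\log\log k}\Big)^{2}\Big)
\qquad\text{and}\qquad |V_H|\geqslant |V_G|^{c/q^4}.
\end{equation}
\end{theorem}

Solving the first inequality for $q$ gives the following statement.

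\begin{corollary}[Polynomially many Steiner vertices]\label{cor:poly}
Let $G$ be as in Theorem \ref{thm:main}, and let $B\geqslant1$. Every cut sparsifier of\,
$G$ with at most $k^B$ vertices has quality at least
\[
\Big(\frac{c\,\log k}{B\,(\log\log k)^2}\Big)^{1/4}.
\]
\end{corollary}

\begin{remark}[The network]
The network $G$ is explicit. Its Steiner vertices are the chambers cut out of $\R^m$ by
the hyperplanes with normals in $\{-1,1\}^m$, where $m$ has order $\log k/\log\log k$,
and its terminals form a net of the unit sphere. Real capacities are inessential. After
scaling and rounding, which changes cut ratios by at most a factor of two, each edge can
be replaced by parallel paths of length two. So the first inequality in \eqref{eq:main}
also holds for a simple unweighted graph.
\end{remark}

\begin{remark}[What remains open]
Theorem \ref{thm:main} does not determine the optimal size for constant quality, and we
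do not know whether quasi-polynomially many vertices always suffice. We also do not know
whether the exponent $1/4$ in Corollary \ref{cor:poly} is the right one. Finally, the
theorem counts vertices of networks. It gives no lower bound for general data structures
that store approximate cut values.
\end{remark}

\subsection{Lipschitz approximation of the Rademacher projection}

Let $\Omega_m:=\{-1,1\}^m$, and let $\nu$ be uniformly distributed on $\Omega_m$. For
$g\colon\Omega_m\to\R$, set
\[
\|g\|_1:=\E|g(\nu)| \qquad\text{and}\qquad Rg:=\E\big[g(\nu)\,\nu\big]\in\R^m .
\]
We write $|\cdot|$ for the Euclidean norm. The operator $R$ has norm $\sqrt m$ from
$L_1$ to Euclidean space. Badly complemented subspaces, such as the Rademacher subspace
of $L_1$, are a classical source of lower bounds for Lipschitz extension \cite{JL84},
and through this link, for sparsifiers without Steiner vertices \cite{MM16}. To deal with
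Steiner vertices we need to know how many points it takes to witness the large norm of
$R$ in a way that survives small perturbations. Our second result shows that the number
is exponential in $m^2$.

\begin{theorem}[Approximation of the Rademacher projection]\label{thm:approx}
Let $H$ be a network, and let $g_v\colon\Omega_m\to[0,1]$ be a function for each
$v\in V_H$. Let $L\geqslant2$ be an integer with $|V_H|\leqslant e^{L^2}$ and
$m\leqslant 2^L$. Then there is a map $\Phi\colon V_H\to\R^m$ such that
\begin{equation}\label{eq:approx1}
|\Phi(v)-Rg_v|\leqslant 4L\,2^{-L}\qquad\text{for all } v\in V_H,
\end{equation}
and
\begin{equation}\label{eq:approx2}
\sum_{\{u,v\}\in E_H}c_H(u,v)\,|\Phi(u)-\Phi(v)|
\leqslant 13\sqrt L\sum_{\{u,v\}\in E_H}c_H(u,v)\,\|g_u-g_v\|_1 .
\end{equation}
\end{theorem}

\begin{remark}[Optimality]
If $|V_H|=n\geqslant2^m$, then one can take $L$ of order $\sqrt{\log n}$, and the
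constant in \eqref{eq:approx2} has order $(\log n)^{1/4}$. This order is best possible;
see Section \ref{sec:optimal}.
\end{remark}

\subsection{Applications: random sparsifiers and flow sparsifiers}

Contracting vertices can only increase terminal cuts. The next statement therefore covers
convex combinations of contractions, with the size measured separately for each term.

\begin{corollary}[Random sparsifiers]\label{cor:random}
Let $G$ and $c$ be as in Theorem \ref{thm:main}. Let $\boldsymbol H$ be a random network
which always dominates $G$ and has at most $n$ vertices. If\,
$\E\,\mc_{\boldsymbol H}(S)\leqslant q\,\mc_G(S)$ for all $S\subseteq T$, then
\eqref{eq:main} holds with $n$ in place of\, $|V_H|$.
\end{corollary}

\begin{remark}[Flows]
A flow sparsifier is also a cut sparsifier of the same quality (see, e.g., \cite{CT25}),
so Theorem \ref{thm:main} applies to flow sparsifiers too. Our exponent $1/4$ is smaller
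than the exponent $0.3$ in \cite{CTY26}. On the other hand, our bound holds for all
polynomial sizes and is not restricted to contractions.
\end{remark}

\section{Outline of the proofs}\label{sec:outline}

This section is informal, and nothing later depends on it.

\subsection{Cheap halfspaces and expensive coordinates}

The network $G$ models Gaussian space in which one may cut only along the hyperplanes
$\nu^\perp$, $\nu\in\Omega_m$. Cutting off one of these halfspaces costs about
$1/\sqrt m$. Yet a flow of constant size can be sent in each coordinate direction, because
it meets every hyperplane at an angle of about $1/\sqrt m$. Prescribing an anisotropic
surface tension through families of weak interfaces is a familiar device in
homogenization; see, e.g., \cite{BK18}.

Let $H$ be a sparsifier of quality $q$. For each $\nu$, choose a minimum cut of $H$ for
the terminals in the corresponding halfspace, and let $g_v(\nu)\in\{0,1\}$ record the side
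of the vertex $v$. The map $v\mapsto Rg_v$ draws $H$ in $\R^m$. The coordinate flows force
this map, and every map close to it, to have average Lipschitz constant at least of order
$\sqrt m/q$. Theorem \ref{thm:approx} then gives $(\log|V_H|)^{1/4}\gtrsim\sqrt m/q$.

\subsection{Compression}

The compression step for Theorem \ref{thm:approx} is loosely inspired by the work of Altschuler, Dodos,
Tikhomirov and Tyros \cite{ADTT25}. They face a map from a random graph into a large
metric space, which carries too much information for concentration estimates to apply.
They keep only its values on a set of \emph{seeds}, accept an additive error, and then
exploit randomness that the retained data do not reveal. Our argument resembles this scheme, with the sign
vector $\nu$ as the reserved randomness, although we use no result of their paper.

In our setting the excess information is in the edges. An edge of $H$ may lie in very few
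of the chosen cuts, and then it reveals much of $\nu$. We therefore place seeds along the
drawing of $H$ and replace each point by an average of nearby seeds, at a resolution
$\sigma$. Suppose that the number of nearby seeds grows by a factor $e^h$ when $\sigma$ is
doubled. Then the derivative of the resulting map behaves like a projection of rank about
$h$, and it shrinks a typical $\nu$ from length $\sqrt m$ to length about $\sqrt h$.

The averaging rule must be Lipschitz with an absolute constant. For this we borrow the
$Q$-aggregation estimator of Rigollet \cite{Ri12} and Dai--Rigollet--Zhang \cite{DRZ12}.
Proposition \ref{prop:compress} is a local form of its oracle inequality.

\subsection{Exceptional cuts and the choice of scale}

The derivative of the compressed map varies only at scale $\sigma$. Hence the sign vectors
that are shrunk badly near a given point can be discarded, provided that their proportion
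is much smaller than $\sigma$. This adds about $\log(1/\sigma)$ to $h$, in the spirit of
the level-one inequality \cite{Ta96}. The details are in Lemma \ref{lem:correct}.

The growth exponents $h$ telescope over dyadic scales, as in the analysis of random
partitions \cite{FRT04}. If $H$ has $n$ vertices, then among $L$ scales there is one at
which $h$ is on average at most about $(\log n)/L$. The Lipschitz constant is then about
$((\log n)/L+L)^{1/2}$, and the best choice is $L\approx\sqrt{\log n}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are natural unless a base is shown. The $\ell_1$ and $\ell_\infty$ norms on
$\R^m$ are denoted by $|\cdot|_1$ and $|\cdot|_\infty$. The operator and Hilbert--Schmidt
norms of a matrix are denoted by $\|\cdot\|_\op$ and $\|\cdot\|_\HS$. We write $\gamma$ for
the standard Gaussian measure on $\R^m$, and $Z$ for a random vector with law $\gamma$. The
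triangle inequality and Bessel's inequality give
\begin{equation}\label{eq:R}
|Rg|\leqslant\sqrt m\,\|g\|_1\qquad\text{and}\qquad |Rg|\leqslant\max_{\Omega_m}|g| .
\end{equation}

\subsection{The Gibbs variational formula}

For a nonempty finite set $A$, let $\Delta(A)$ be the set of probability vectors on $A$.
For every $\phi\colon A\to\R$ and $\tau>0$,
\begin{equation}\label{eq:gibbs}
\min_{p\in\Delta(A)}\ \sum_{a\in A}p_a\big(\phi(a)+\tau\log p_a\big)
=-\tau\log\sum_{a\in A}e^{-\phi(a)/\tau},
\end{equation}
and the minimum is attained when $p_a$ is proportional to $e^{-\phi(a)/\tau}$.

\subsection{A tail estimate}

The following estimate is standard (see, e.g., \cite{HKZ12}). We include its short proof.

\begin{lemma}\label{lem:tail}
Let $M$ be an $m\times m$ matrix with $\|M\|_\op\leqslant2$. Then, for every $\lambda>0$,
\[
\Prob\big[\,|M\nu|^2\geqslant 2\|M\|_\HS^2+16\lambda\,\big]\leqslant e^{-\lambda}.
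\]
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_m\leqslant2$ be the singular values of $M$, and take $Z$ independent of
$\nu$. We use the inequality $\cosh t\leqslant e^{t^2/2}$, and then the inequality
$(1-t)^{-1/2}\leqslant e^t$ for $t\in[0,1/2]$:
\[
\E e^{|M\nu|^2/16}=\E e^{\langle Z,M\nu\rangle/\sqrt8}
\leqslant\E e^{|M^{\mathsf T}Z|^2/16}
=\prod_{i=1}^m\Big(1-\frac{s_i^2}{8}\Big)^{-1/2}\leqslant e^{\|M\|_\HS^2/8}.
\]
Now apply Markov's inequality.
\end{proof}

\part{Approximation of the Rademacher projection}

\section{Compression onto seeds}\label{sec:compress}

In this section $A\subseteq\R^m$ is a nonempty finite set, whose elements we call seeds.

\begin{definition}[Local growth]\label{def:growth}
For $x\in\R^m$ and $\sigma>0$, set
\[
N_\sigma(x):=\sum_{a\in A}\exp\Big(-\frac{|a-x|^2}{8\sigma^2}\Big)
\qquad\text{and}\qquad
h_\sigma(x):=\log\frac{N_{2\sigma}(x)}{N_\sigma(x)}\geqslant0 .
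\]
\end{definition}

\begin{proposition}[Compression]\label{prop:compress}
For every $\sigma>0$ there is a smooth map $F\colon\R^m\to\R^m$ such that, for all
$x,x'\in\R^m$,
\begin{gather}
\|DF(x)\|_\op\leqslant2,\qquad
\|DF(x)-DF(x')\|_\op\leqslant\frac{2}{\sigma}\,|x-x'|,\label{eq:F1}\\
|F(x)-x|^2\leqslant16\sigma^2h_\sigma(x),\qquad
\|DF(x)\|_\HS^2\leqslant16\,h_\sigma(x).\label{eq:F2}
\end{gather}
\end{proposition}

\begin{proof}
Put $\tau:=16\sigma^2$. For $p\in\Delta(A)$ let $z(p):=\sum_ap_aa$, and for $y\in\R^m$ let
\[
J_y(p):=|y-z(p)|^2+\sum_{a\in A}p_a\big(|y-a|^2+\tau\log p_a\big).
\]
The function $J_y$ is continuous and strictly convex on $\Delta(A)$, so it has a unique
minimizer $p^y$. Set $F_0(y):=z(p^y)$.

\begin{lemma}\label{lem:lip}
The map $F_0$ is $2$-Lipschitz.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:lip}]
Expanding the squares gives
\begin{equation}\label{eq:expand}
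J_y(p)=2|y|^2-4\langle y,z(p)\rangle+|z(p)|^2
+\sum_{a\in A}p_a\big(|a|^2+\tau\log p_a\big).
\end{equation}
Thus $J_y(p)-|z(p)|^2$ is convex in $p$. For $p\in\Delta(A)$ and $t\in(0,1)$ it follows that
\[
J_y(p^y)\leqslant J_y\big((1-t)p^y+tp\big)
\leqslant(1-t)J_y(p^y)+tJ_y(p)-t(1-t)\,|z(p)-F_0(y)|^2 .
\]
Letting $t\to0$, we get $J_y(p)-J_y(p^y)\geqslant|z(p)-F_0(y)|^2$. Apply this with
$p=p^{y'}$, exchange the roles of $y$ and $y'$, and add the two inequalities. By
\eqref{eq:expand}, the result is
\[
4\big\langle y-y',F_0(y)-F_0(y')\big\rangle\geqslant2\,|F_0(y)-F_0(y')|^2 .
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:risk}
For every $x\in\R^m$, we have\,
$\E|F_0(x+\sigma Z)-x|^2\leqslant16\sigma^2h_\sigma(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:risk}]
For $\xi\in\R^m$ and $p\in\Delta(A)$,
\begin{equation}\label{eq:shift}
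J_{x+\xi}(p)-2|\xi|^2=|z(p)-x|^2
+\sum_{a\in A}p_a\big(|a-x|^2-4\langle\xi,a-x\rangle+\tau\log p_a\big).
\end{equation}
At $p=p^{x+\xi}$, formula \eqref{eq:gibbs} shows that \eqref{eq:shift} is at least
\[
|F_0(x+\xi)-x|^2
-\tau\log\sum_{a\in A}\exp\Big(\frac{4\langle\xi,a-x\rangle-|a-x|^2}{\tau}\Big).
\]
Next, let $p^*_a:=e^{-2|a-x|^2/\tau}/N_\sigma(x)$. This is a probability vector that does
not depend on $\xi$. Since $|z(p^*)-x|^2\leqslant\sum_ap^*_a|a-x|^2$, the value of
\eqref{eq:shift} at $p=p^*$ is at most
\[
-\tau\log N_\sigma(x)-4\langle\xi,z(p^*)-x\rangle .
\]
By the minimality of $p^{x+\xi}$, the first of these two bounds is at most the second.
Put $\xi=\sigma Z$ and take expectations. The linear term has mean zero. Moreover, by the
choice of $\tau$,
\[
\E\exp\Big(\frac{4\sigma\langle Z,a-x\rangle-|a-x|^2}{\tau}\Big)
=\exp\Big(-\frac{|a-x|^2}{32\sigma^2}\Big).
\]
Jensen's inequality for the logarithm now gives
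$\E|F_0(x+\sigma Z)-x|^2\leqslant\tau\log N_{2\sigma}(x)-\tau\log N_\sigma(x)$.
\end{proof}

Define $F(x):=\E F_0(x+\sigma Z)$, and let $\varphi_\sigma$ be the density of $\sigma Z$.
The map $F$ is smooth. By Lemma \ref{lem:lip}, $F_0$ is differentiable almost everywhere
with $\|DF_0\|_\op\leqslant2$, and
\[
DF(x)=\int_{\R^m}DF_0(y)\,\varphi_\sigma(y-x)\,dy .
\]
The derivative of $\varphi_\sigma$ in a unit direction has $L_1$ norm
$\sqrt{2/\pi}/\sigma$. Hence
$\int|\varphi_\sigma(y-x)-\varphi_\sigma(y-x')|\,dy\leqslant|x-x'|/\sigma$, and
\eqref{eq:F1} follows.

The first estimate in \eqref{eq:F2} follows from Lemma \ref{lem:risk} and Jensen's
inequality. For the second, we differentiate the Gaussian density instead and obtain
\[
DF(x)=\frac1\sigma\,\E\big[\big(F_0(x+\sigma Z)-x\big)Z^{\mathsf T}\big].
\]
The coordinates of $Z$ are orthonormal in $L_2$. Bessel's inequality, applied to each row,
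gives $\|DF(x)\|_\HS^2\leqslant\sigma^{-2}\,\E|F_0(x+\sigma Z)-x|^2$. Lemma \ref{lem:risk}
completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:approx}}\label{sec:approx}

\subsection{Discarding the exceptional sign vectors}

The map $g\mapsto F(Rg)$ can still have a large Lipschitz constant, because $DF(x)$ shrinks
only most of the sign vectors. The next lemma removes the contribution of the others.

\begin{lemma}[Correction]\label{lem:correct}
Let $\sigma,\lambda>0$, let $F\colon\R^m\to\R^m$ be a smooth map satisfying \eqref{eq:F1},
and set
\[
r(x):=\big(2\|DF(x)\|_\HS^2+16\lambda\big)^{1/2}.
\]
Then there is a map $\Psi\colon[0,1]^{\Omega_m}\to\R^m$ with the following properties.
\begin{enumerate}
\item[(i)] For every $g$, we have $|\Psi(g)-F(Rg)|\leqslant2\sqrt m\,e^{-\lambda}$.
\item[(ii)] For every $g_0,g_1$, writing $g_t:=(1-t)g_0+tg_1$, we have
\[
|\Psi(g_1)-\Psi(g_0)|\leqslant
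\Big(\int_0^1r(Rg_t)\,dt+\frac{5m\,e^{-\lambda}}{\sigma}\Big)\|g_1-g_0\|_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\R^m$ and $\nu\in\Omega_m$, write
\[
DF(x)\nu=P(x,\nu)+X(x,\nu),
\]
where $P(x,\nu)$ is the point nearest to $DF(x)\nu$ in the closed ball of radius $r(x)$
about the origin. Then $|P(x,\nu)|\leqslant r(x)$ and $|X(x,\nu)|\leqslant2\sqrt m$. Call
$\nu$ \emph{exceptional at $x$} if $|DF(x)\nu|\geqslant r(x)$. By Lemma \ref{lem:tail}, for
each $x$ this has probability at most $e^{-\lambda}$. If $\nu$ is not exceptional at $x$,
then, by continuity, $X(\cdot,\nu)$ vanishes in a neighborhood of $x$.

The difference between a vector $w$ and its nearest point in the ball of radius $r$ is a
$1$-Lipschitz function of $w$, and also of $r$. By \eqref{eq:F1}, the map
$x\mapsto DF(x)\nu$ is $(2\sqrt m/\sigma)$-Lipschitz. Since
$\|\cdot\|_\HS\leqslant\sqrt m\,\|\cdot\|_\op$, the function $r$ is
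$(2\sqrt{2m}/\sigma)$-Lipschitz. Therefore $X(\cdot,\nu)$ is $(5\sqrt m/\sigma)$-Lipschitz.

Define
\[
\Psi(g):=F(Rg)-\E\big[g(\nu)\,X(Rg,\nu)\big].
\]
Part (i) holds because $0\leqslant g\leqslant1$ and $X(Rg,\nu)=0$ unless $\nu$ is
exceptional at $Rg$.

For part (ii), put $f:=g_1-g_0$ and $x_t:=Rg_t$, so that
$\frac{d}{dt}x_t=Rf=\E[f(\nu)\nu]$. The functions $t\mapsto X(x_t,\nu)$ are Lipschitz, and
there are finitely many of them. Hence $t\mapsto\Psi(g_t)$ is Lipschitz and, for almost
every $t$,
\begin{align*}
\frac{d}{dt}\Psi(g_t)
&=\E\big[f(\nu)\,DF(x_t)\nu\big]-\E\big[f(\nu)\,X(x_t,\nu)\big]
 -\E\Big[g_t(\nu)\,\frac{d}{dt}X(x_t,\nu)\Big]\\
&=\E\big[f(\nu)\,P(x_t,\nu)\big]-\E\Big[g_t(\nu)\,\frac{d}{dt}X(x_t,\nu)\Big].
\end{align*}
The first term has norm at most $r(x_t)\|f\|_1$. In the second term, only the sign vectors
that are exceptional at $x_t$ contribute. By \eqref{eq:R}, its norm is at most
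\[
e^{-\lambda}\cdot\frac{5\sqrt m}{\sigma}\,|Rf|
\leqslant\frac{5m\,e^{-\lambda}}{\sigma}\,\|f\|_1 .
\]
Integrating over $t\in[0,1]$ proves (ii).
\end{proof}

\subsection{Completion of the proof}

Let $H$, $(g_v)_{v\in V_H}$ and $L$ be as in Theorem \ref{thm:approx}, and put $n:=|V_H|$.
Orient the edges arbitrarily. For an edge $e=(u,v)$ and $t\in[0,1]$, set
\[
x_e(t):=(1-t)Rg_u+tRg_v,\qquad w_e:=c_H(u,v)\,\|g_u-g_v\|_1,\qquad
W:=\sum_{e\in E_H}w_e .
\]

\subsection*{Step 1: choice of the seeds}
Let $A$ consist of the points $Rg_v$, $v\in V_H$, together with the points
$x_e(i\,4^{-L})$ for $e\in E_H$ and integers $0<i<4^L$. Then $|A|\leqslant n^24^L$. By
\eqref{eq:R}, each segment $x_e([0,1])$ has length at most one. So every point of these
segments is within distance $4^{-L}$ of $A$.

\subsection*{Step 2: choice of the scale}
Let $x$ be any point within distance $4^{-L}$ of $A$. Then $N_{4^{-L}}(x)\geqslant e^{-1/8}$
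and $N_{2^{-L}}(x)\leqslant|A|$. Using $\log n\leqslant L^2$ and $L\geqslant2$, we obtain
\begin{equation}\label{eq:telescope}
\sum_{j=L+1}^{2L}h_{2^{-j}}(x)=\log\frac{N_{2^{-L}}(x)}{N_{4^{-L}}(x)}
\leqslant2\log n+L\log4+\frac18\leqslant3L^2 .
\end{equation}
By averaging over $j$, there is $\sigma\in\{2^{-L-1},\dots,2^{-2L}\}$ such that
\begin{equation}\label{eq:goodscale}
\sum_{e\in E_H}w_e\int_0^1h_\sigma\big(x_e(t)\big)\,dt\leqslant3L\,W .
\end{equation}
The summands in \eqref{eq:telescope} are nonnegative, so we also have
$h_\sigma(Rg_v)\leqslant3L^2$ for every $v\in V_H$.

\subsection*{Step 3: definition of $\Phi$}
Let $F$ be given by Proposition \ref{prop:compress} for this $A$ and $\sigma$. Let $\Psi$
be given by Lemma \ref{lem:correct} for this $F$ and $\lambda:=3L$. Set
$\Phi(v):=\Psi(g_v)$. Since $m\leqslant2^L$, $\sigma\geqslant4^{-L}$, $e^3>20$ and
$L\geqslant2$,
\begin{equation}\label{eq:small}
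2\sqrt m\,e^{-\lambda}\leqslant2^{-L}\qquad\text{and}\qquad
\frac{5m\,e^{-\lambda}}{\sigma}\leqslant5\Big(\frac25\Big)^L\leqslant1 .
\end{equation}
By \eqref{eq:F2}, Lemma \ref{lem:correct}(i) and the bound $\sigma\leqslant2^{-L-1}$,
\[
|\Phi(v)-Rg_v|\leqslant4\sigma\sqrt{3L^2}+2^{-L}
\leqslant\big(2\sqrt3\,L+1\big)2^{-L}\leqslant4L\,2^{-L},
\]
which is \eqref{eq:approx1}.

Next, \eqref{eq:F2} gives $r(x)^2\leqslant32h_\sigma(x)+48L$. By \eqref{eq:goodscale} and
the Cauchy--Schwarz inequality,
\[
\sum_{e\in E_H}w_e\int_0^1r\big(x_e(t)\big)\,dt
\leqslant\sqrt{96L+48L}\;W=12\sqrt L\,W .
\]
By Lemma \ref{lem:correct}(ii) and \eqref{eq:small}, the left-hand side of
\eqref{eq:approx2} is therefore at most $(12\sqrt L+1)W\leqslant13\sqrt L\,W$. This proves
Theorem \ref{thm:approx}. \qed

\part{Lower bounds for cut sparsifiers}

\section{The network}\label{sec:network}

Let $m\geqslant3$, and put $\eta:=1/(10m^{3/2})$.

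\subsection{Terminals}

Let $T$ be any finite subset of the unit sphere of $\R^m$ such that every unit vector is
within distance $\eta$ of $T$. By the usual volume argument, such sets exist with at most
$(1+2/\eta)^m\leqslant(21m^{3/2})^m$ points. Adding points preserves the property. For
$t\in T$, let $C_t$ be the set of $y\neq0$ for which $t$ is the point of $T$ nearest to
$y/|y|$, with ties broken by a fixed order on $T$. For $S\subseteq T$, set
\[
C_S:=\bigcup_{t\in S}C_t\qquad\text{and}\qquad b(S):=\int_{C_S}y\,d\gamma(y)\in\R^m,
\]
and write $b(t):=b(\{t\})$. Note that
\begin{equation}\label{eq:b}
\sum_{t\in T}b(t)=0\qquad\text{and}\qquad\sum_{t\in T}|b(t)|\leqslant\E|Z|\leqslant\sqrt m .
\end{equation}

\subsection{Steiner vertices and edges}

The $2^{m-1}$ hyperplanes $\nu^\perp$, $\nu\in\Omega_m$, divide $\R^m$ into open cones,
which we call \emph{chambers}. Since $N$ hyperplanes divide $\R^m$ into at most
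$\sum_{i\leqslant m}\binom Ni\leqslant(N+1)^m$ regions, there are at most $2^{m^2}$
chambers. Each facet of a chamber is shared with exactly one other chamber. Up to null
sets, each of the hyperplanes is tiled by such facets. For a subset $\Sigma$ of a finite
union of hyperplanes, let $\gamma^+(\Sigma)$ be the integral of the Gaussian density over
$\Sigma$ with respect to $(m-1)$-dimensional area. Thus
$\gamma^+(\nu^\perp)=1/\sqrt{2\pi}$.

\begin{definition}[The network $G(m,T)$]\label{def:network}
The vertices of\, $G(m,T)$ are the chambers and the terminals $t\in T$. Its edges are of
two kinds.
\begin{enumerate}
\item[(1)] Two chambers with a common facet $\Sigma$ are joined by an edge of capacity
$\gamma^+(\Sigma)/\sqrt m$.
\item[(2)] A chamber $K$ and a terminal $t$ are joined by an edge of capacity
$\int_{K\cap C_t}|y|\,d\gamma(y)$, whenever this number is positive.
\end{enumerate}
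\end{definition}

For $\nu\in\Omega_m$, put $S_\nu:=\{t\in T\colon\langle\nu,t\rangle>0\}$.

\begin{proposition}[Cuts of the network]\label{prop:network}
The network $G=G(m,T)$ has the following properties.
\begin{enumerate}
\item[(i)] For every $S\subseteq T$, we have\, $\mc_G(S)\geqslant|b(S)|_\infty$.
\item[(ii)] For every $\nu\in\Omega_m$, we have\, $\mc_G(S_\nu)\leqslant1/(2\sqrt m)$ and\,
$\langle\nu,b(S_\nu)\rangle\geqslant\sqrt m/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U\subseteq V_G$ and $S:=U\cap T$. Let $O$ be the union of the chambers in $U$, and let
$\Sigma$ be the union of the facets that separate a chamber in $U$ from a chamber outside
$U$. By Definition \ref{def:network},
\begin{equation}\label{eq:cap}
\cut_G(U)=\frac{\gamma^+(\Sigma)}{\sqrt m}+\int_{O\triangle C_S}|y|\,d\gamma(y).
\end{equation}

Fix $i\in\{1,\dots,m\}$. The $i$-th partial derivative of the Gaussian density is $-y_i$
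times the density. Apply the divergence theorem to each chamber in $U$ and add. The
contributions of the facets between two chambers of $U$ cancel. On the remaining facets,
the $i$-th coordinate of the unit normal is $\pm1/\sqrt m$. Hence
$|\int_Oy_i\,d\gamma|\leqslant\gamma^+(\Sigma)/\sqrt m$, and so
\[
|b(S)_i|\leqslant\Big|\int_Oy_i\,d\gamma\Big|+\int_{O\triangle C_S}|y|\,d\gamma
\leqslant\cut_G(U).
\]
This proves (i).

For (ii), let $O_\nu:=\{y\colon\langle\nu,y\rangle>0\}$ and $\theta:=\nu/\sqrt m$. Suppose
that $y\in C_t$ lies in $O_\nu\triangle C_{S_\nu}$. Then exactly one of
$\langle\theta,y/|y|\rangle$ and $\langle\theta,t\rangle$ is positive. These two numbers
differ by at most $\eta$, so $|\langle\theta,y/|y|\rangle|\leqslant\eta$.

The length and the direction of $Z$ are independent. For $m\geqslant3$, the density of
$\langle\theta,Z/|Z|\rangle$ is at most
$\Gamma(\frac m2)/(\sqrt\pi\,\Gamma(\frac{m-1}{2}))\leqslant\sqrt{m/(2\pi)}$. Consequently,
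\begin{equation}\label{eq:error}
\int_{O_\nu\triangle C_{S_\nu}}|y|\,d\gamma(y)
\leqslant\sqrt m\cdot2\eta\sqrt{\frac{m}{2\pi}}\leqslant\eta m=\frac{1}{10\sqrt m}.
\end{equation}
Let $U$ consist of $S_\nu$ and the chambers contained in $O_\nu$. By \eqref{eq:cap} and
\eqref{eq:error},
\[
\mc_G(S_\nu)\leqslant\frac1{\sqrt m}\Big(\frac1{\sqrt{2\pi}}+\frac1{10}\Big)
\leqslant\frac1{2\sqrt m}.
\]
Finally, $\int_{O_\nu}\langle\theta,y\rangle\,d\gamma=1/\sqrt{2\pi}$. By \eqref{eq:error}
and $m\geqslant3$,
\[
\langle\nu,b(S_\nu)\rangle\geqslant\sqrt m\Big(\frac1{\sqrt{2\pi}}-\frac1{10\sqrt m}\Big)
\geqslant\frac{\sqrt m}{3}.\qedhere
\]
\end{proof}

\section{Completion of the proof of Theorem \ref{thm:main}}\label{sec:completion}

We first show that, in a network which dominates $G(m,T)$, no map close to the Rademacher
projection of the cuts can have small total variation.

\begin{lemma}\label{lem:dual}
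Let $H$ be a network that dominates $G(m,T)$. For each $\nu\in\Omega_m$, let
$U_\nu\subseteq V_H$ satisfy $U_\nu\cap T=S_\nu$. Set $g_v(\nu):=1$ if $v\in U_\nu$, and
$g_v(\nu):=0$ otherwise. Then
\begin{equation}\label{eq:cost}
\sum_{\{u,v\}\in E_H}c_H(u,v)\,\|g_u-g_v\|_1=\E\,\cut_H(U_\nu).
\end{equation}
Moreover, if\, $\Phi\colon V_H\to\R^m$ satisfies $|\Phi(t)-Rg_t|\leqslant1/12$ for all
$t\in T$, then
\begin{equation}\label{eq:dual}
\sum_{\{u,v\}\in E_H}c_H(u,v)\,|\Phi(u)-\Phi(v)|\geqslant\frac14 .
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{eq:cost} follows by exchanging the sum and the expectation. By Proposition
\ref{prop:network}(ii),
\[
\sum_{t\in T}\langle b(t),Rg_t\rangle=\E\,\langle b(S_\nu),\nu\rangle
\geqslant\frac{\sqrt m}{3}.
\]
Together with \eqref{eq:b} and the assumption on $\Phi$, this gives
\begin{equation}\label{eq:pairing}
\sum_{t\in T}\langle b(t),\Phi(t)\rangle\geqslant\frac{\sqrt m}{3}-\frac{\sqrt m}{12}
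=\frac{\sqrt m}{4}.
\end{equation}

For $i\in\{1,\dots,m\}$ and $s\in\R$, let $U_{i,s}:=\{v\in V_H\colon\Phi(v)_i>s\}$. Since
$H$ dominates $G(m,T)$, Proposition \ref{prop:network}(i) gives
$b(U_{i,s}\cap T)_i\leqslant\cut_H(U_{i,s})$. The vectors $b(t)$ sum to zero, so
\[
\sum_{t\in T}b(t)_i\,\Phi(t)_i=\int_\R b(U_{i,s}\cap T)_i\,ds
\leqslant\int_\R\cut_H(U_{i,s})\,ds
=\sum_{\{u,v\}\in E_H}c_H(u,v)\,|\Phi(u)_i-\Phi(v)_i| .
\]
Sum over $i$, use $|\cdot|_1\leqslant\sqrt m\,|\cdot|$, and compare with
\eqref{eq:pairing}.
\end{proof}

\begin{theorem}[Incompressibility, quantitative form]\label{thm:quant}
Let $H$ be a network that dominates $G(m,T)$. Let $L\geqslant10$ be an integer with
$|V_H|\leqslant e^{L^2}$ and $m\leqslant2^L$. Then
\[
\E\,\mc_H(S_\nu)\geqslant\frac{1}{52\sqrt L}.
\]
\end{theorem}

\begin{proof}
For each $\nu$, choose $U_\nu$ attaining $\mc_H(S_\nu)$, and define $g_v$ as in Lemma
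\ref{lem:dual}. Let $\Phi$ be given by Theorem \ref{thm:approx}. Since $L\geqslant10$, we
have $4L2^{-L}\leqslant1/12$. Combining \eqref{eq:dual}, \eqref{eq:approx2} and
\eqref{eq:cost}, we get $\frac14\leqslant13\sqrt L\;\E\,\mc_H(S_\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:random}]
Let $k$ be large, and let $m$ be the largest integer with $(21m^{3/2})^m\leqslant k$. Then
\begin{equation}\label{eq:m}
m=\Big(\frac23+o(1)\Big)\frac{\log k}{\log\log k}\qquad\text{and}\qquad
2^m\leqslant k\leqslant2^{m^2}.
\end{equation}
Choose $T$ as in Section \ref{sec:network} with exactly $k$ points, and let $G:=G(m,T)$.
Then $|V_G|\leqslant2^{m^2+1}\leqslant e^{m^2}$.

Let $\boldsymbol H$, $n$ and $q$ be as in Corollary \ref{cor:random}. Theorem
\ref{thm:main} is the special case in which $\boldsymbol H$ is deterministic and
$n=|V_H|$. Put $L:=\lceil\sqrt{\log n}\,\rceil$. Since $n\geqslant k\geqslant2^m$ and $m$
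is large, we have $L\geqslant10$, $m\leqslant2^L$ and $L\leqslant2\sqrt{\log n}$.

Apply Theorem \ref{thm:quant} to each realization of $\boldsymbol H$, and average. By
Proposition \ref{prop:network}(ii),
\[
\frac{1}{52\sqrt L}\leqslant q\;\E\,\mc_G(S_\nu)\leqslant\frac{q}{2\sqrt m}.
\]
Hence $L\geqslant m/(676q^2)$, and therefore
\[
\log n\geqslant\frac{L^2}{4}\geqslant\frac{m^2}{1352^2\,q^4}.
\]
Both inequalities in \eqref{eq:main} now follow, the first from \eqref{eq:m} and the
second from $\log|V_G|\leqslant m^2$.
\end{proof}

\section{Optimality of Theorem \ref{thm:approx}}\label{sec:optimal}

The same network shows that the factor $\sqrt L$ in \eqref{eq:approx2} has the right order,
even if a constant approximation error is allowed.

\begin{proposition}\label{prop:optimal}
For every sufficiently large $m$ there are a network $H$ with at most $e^{m^2}$ vertices
and functions $g_v\colon\Omega_m\to\{0,1\}$, $v\in V_H$, with the following property.
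Every $\Phi\colon V_H\to\R^m$ with $\max_v|\Phi(v)-Rg_v|\leqslant1/12$ satisfies
\[
\sum_{\{u,v\}\in E_H}c_H(u,v)\,|\Phi(u)-\Phi(v)|
\geqslant\frac{\sqrt m}{2}\sum_{\{u,v\}\in E_H}c_H(u,v)\,\|g_u-g_v\|_1>0 .
\]
\end{proposition}

\begin{proof}
Take $H=G(m,T)$ with $|T|\leqslant(21m^{3/2})^m$, so that $|V_H|\leqslant e^{m^2}$. Let
$U_\nu$ attain $\mc_H(S_\nu)$, and define $g_v$ as in Lemma \ref{lem:dual}. By
\eqref{eq:cost} and Proposition \ref{prop:network}, the sum on the right-hand side is
positive and at most $1/(2\sqrt m)$. By \eqref{eq:dual}, the left-hand side is at least
$1/4$.
\end{proof}

For this network, Theorem \ref{thm:approx} applies with $L=m$ and gives the constant
$13\sqrt m$. The upper and lower bounds thus differ by a factor of at most $26$.

\end{document}
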